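\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Couplings, biased coins, and the cost of \\ asynchronous Byzantine agreement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Randomization allows $n$ processes to reach Byzantine agreement over an asynchronous network, even against an adversary who sees every state and every message. The best known lower bounds in this model, $\Omega(n)$ rounds and $\Omega(n^2)$ messages, already hold for crash faults, and it has been open whether Byzantine faults force more. We show that they do. Every protocol that is always safe, terminates almost surely, and tolerates a constant fraction of faults needs $\Omega(n^2)$ rounds and $\Omega(n^3)$ messages in expectation. This holds even if the faulty processes are chosen in advance and do nothing but bias their own coins. For $t = \Omega(\sqrt n)$ adaptively chosen faults, the bounds are $\Omega(t^4/n^2)$ and $\Omega(t^4/n)$. The proof first reduces an arbitrary protocol to a random walk with bounded steps, by means of a real-valued version of valence. It then specifies a \textit{target distribution} for the coins that confines this walk and realizes the target by a \textit{coupling} that leaves most processes with their natural coins.
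\end{abstract}

\section{Introduction}
In Byzantine agreement, $n$ processes with binary inputs must decide on a common value although up to $t < n/3$ of them behave arbitrarily. When the network is asynchronous, no deterministic protocol can do this \citep{flp1985}, but randomized protocols can \citep{benor1983, bracha1987}. The original protocols work in the \textit{full-information} model, where there are no private channels, no cryptography and no trusted coin. For $t$ linear in $n$, they take exponentially many rounds.

Polynomial protocols came three decades later. \citet{king2016} obtained expected latency $O(n^{2.5})$, with unrestricted local computation, when $t$ is a small constant fraction of $n$. \citet{huang2024} obtained $\widetilde O(n^4)$ for any fixed fraction below $1/3$. Meanwhile, the lower bound has remained the one that \citet{attiya2008} proved for crash faults: $\Omega(n^2)$ steps in total, or $\Omega(n)$ rounds. \citet{efron2026}, who recently settled the synchronous problem up to logarithmic factors, records this as the state of the art and the asynchronous question as unresolved. The bound cannot be improved much using crashes alone, since crash faults can be tolerated with $O(n^2 \log^2 n)$ messages \citep{alistarh2018}. The question is therefore whether Byzantine faults are more expensive than crashes at all.

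Our approach has a parallel in a different field. \citet{levis2024} study interventions that change the distribution of a treatment from its natural law to a target law $Q$. They observe that $Q$ does not determine the intervention, since any coupling of the two laws gives a policy with the same target. They also show that the price of an intervention, in their case its sensitivity to unmeasured confounding, is paid only where it departs from the natural value. One should therefore fix the target first, and then choose the coupling that makes this price small. We treat a Byzantine adversary as such a policy, acting on the coins of the processes and paying once for each process whose coins it touches.

In this work, we prove that Byzantine faults are polynomially more expensive than crashes. For $t = \Omega(n)$, every protocol can be made to run for $\Omega(n^2)$ rounds, and to have its correct processes send $\Omega(n^3)$ messages, before anyone decides. Both bounds exceed the previous ones by a factor of $n$. They place no restriction on message size, memory or computation, and they hold even when the faulty set is fixed before the execution starts. To our knowledge, the second is the first superquadratic lower bound on the number of messages needed for Byzantine agreement with unrestricted protocols. It needs both asynchrony and Byzantine faults, because synchronous agreement is possible with $O(n^2)$ bits \citep{berman1992}.

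\subsection{Related work on lower bounds for agreement}
One family of lower bounds uses only delays and crashes. It starts with the valence argument of \citet{flp1985}, which \citet{aspnes1998} and \citet{barjoseph1998} extended to randomized protocols and \citet{attiya2008} made tight. We borrow from this line of work the organization of executions into layers, and the use of chains of configurations in which neighbors differ at one process. A second family gives exponential bounds, but only for restricted protocols, such as fully symmetric or forgetful ones, or against an adversary who can erase memories \citep{lewko2011, lewko2013}. On the algorithmic side, \citet{kapron2010} achieve polylogarithmic time against a static adversary. Their protocols fail with small probability, so our results do not apply to them.

A third family is closest to our work, and concerns adversaries who steer a random process by corrupting few participants. \citet{haitner2020} attack coin-flipping protocols by splitting the messages of each party into segments, and corrupting each segment by lottery. Building on this and on \citet{etesami2020}, \citet{efron2026} shows that an event of probability $p$ can be forced by $O(\sqrt{n \log(1/p)})$ adaptive corruptions, and applies this to a rare slow execution of a synchronous protocol. We owe the segments and lotteries of Section~\ref{sec:policies} to these papers, and the plan of sustaining a slow execution by corrupting coins to \citet{efron2026}. These tools do not by themselves improve the asynchronous bound. The known probability of surviving $R$ asynchronous rounds is $e^{-O(R)}$ \citep{attiya2010}, and forcing such an event gives $R = \Omega(n)$ again. What is needed is a way to stall a protocol that costs only $O(1/n)$ in log-probability per round. The valence function of Section~\ref{sec:valence} provides this.

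\subsection{Structure of the paper}
Section~\ref{sec:setup} describes the model and gives an example that explains the exponents. Section~\ref{sec:methods} develops the three components of the argument: a coupling, a quantitative valence, and a target distribution. Section~\ref{sec:bounds} assembles them into an adversary and states the lower bounds. Section~\ref{sec:discussion} discusses what remains open. All proofs are in the appendices, and they do not rely on any of the results cited above.

\section{Agreement Protocols and Motivation}\label{sec:setup}
Consider processes $1, \dots, n$, with a reliable channel from each process to each other process, and fix an integer $1 \le t < n/3$. A \textit{configuration} $C$ lists the state of every process and the pending messages in every channel. Initially the channels are empty, and the state of each process consists of its input bit and an unused start signal.

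Protocols are message-driven. In a \textit{step}, a process consumes its start signal, if unused, and a batch of pending messages. It then flips coins, changes state, and sends finitely many messages. A process with nothing to consume takes no step. A protocol written for one message at a time is covered by feeding it the batch in a fixed order. We call the new state together with the messages sent the \textit{outcome} of the step. The protocol specifies a discrete distribution for the outcome, which we call its \textit{natural law}. Decisions are irrevocable and are recorded in the state. A configuration is \textit{reachable} if it arises from an initial one through finitely many steps with outcomes of positive probability.

\begin{definition}\label{def:round}
Let $S_1, \dots, S_n$ be sets of at most $t$ processes. In the \textit{round} with pattern $(S_1, \dots, S_n)$, each process $p$ takes a step whose batch consists of all messages to $p$, pending at the start of the round, from senders outside $S_p$. If $S_p = S$ for every $p$, we call it an \textit{$S$-round}.
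\end{definition}

Thus, in a round, every process catches up with all but $t$ of the others. Under the natural laws, the outcomes in a round are independent. We assume two properties of the protocol.

\begin{assumption}[Safety]\label{ass:safety}
No reachable configuration contains two different decisions. If all inputs equal $v$, no configuration reachable from them contains the decision $1 - v$.
\end{assumption}

\begin{assumption}[Termination]\label{ass:term}
For every reachable $C$ and every $S$ with $|S| \le t$, repeated $S$-rounds started at $C$ lead with probability one to a configuration in which all processes outside $S$ have decided.
\end{assumption}

\noindent Both hold for any protocol that achieves agreement, validity and termination with probability one against $t$ Byzantine faults, even static ones. Indeed, a reachable configuration occurs with positive probability under some fixed schedule without faults, which gives Assumption~\ref{ass:safety}. For Assumption~\ref{ass:term}, the adversary corrupts $S$ and follows that schedule. If $C$ occurs, it silences $S$ and drops the undelivered messages of $S$.

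The adversary is computationally unbounded. It chooses the inputs, sees the configuration, schedules steps and deliveries, and corrupts at most $t$ processes. It is \textit{static} if it chooses these processes at the start, and \textit{adaptive} if it may choose them between steps. Our adversaries never see a coin before it is flipped, and their corrupted processes only produce outcomes that have positive probability under the natural law. Every configuration they produce is therefore reachable.

\subsection{Motivating example}\label{sec:example}
The following informal calculation is not used in the proofs. Take $t$ proportional to $n$, and suppose the processes try to obtain a common coin by repeatedly broadcasting random $\pm 1$ votes and adding them up, as in \citet{bracha1991}. By delaying $t$ votes, the scheduler can move the total that a process sees by about $t$, so the coin is of no use until the true total leaves an interval of length about $n$. With fair votes this happens after about $n^2$ votes, which is the crash bound.

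Suppose instead that every vote has a bias of order $1/n$, directed towards the center of the interval. The total can then be confined for much longer. The adversary would like to impose this target distribution on $\varepsilon n^3$ votes, that is, on $\varepsilon n^2$ votes per process.

The cost depends entirely on the coupling. Redrawing every vote from the target requires corrupting all $n$ processes. Coupling each vote maximally with its natural value changes a vote only with probability about $1/n$. But this still changes about $\varepsilon n$ votes of every process, so again all are corrupted. Now consider the whole sequence of votes of one process. Its likelihood ratio, target against natural, is a product of $\varepsilon n^2$ factors $1 \pm O(1/n)$, and typically stays within $O(\sqrt{\varepsilon})$ of one. The target is thus close to a mixture with weight $1 - O(\sqrt\varepsilon)$ on the natural law, and it suffices to corrupt a fraction $O(\sqrt{\varepsilon})$ of the processes. The rest of the paper shows that every protocol contains a random walk of this kind.

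\section{General Methodology}\label{sec:methods}
In Section~\ref{sec:policies}, we show how to realize a gently tilted distribution of outcomes while corrupting few processes. In Section~\ref{sec:valence}, we extract a random walk from an arbitrary protocol. In Section~\ref{sec:target}, we choose the tilt that confines it.

\subsection{$Q$-policies}\label{sec:policies}
Fix $\delta \in (0, 1/60]$, and consider an execution with a bounded number of steps. The \textit{transcript} is the record of the steps taken so far and of their outcomes. Suppose the transcript determines whether there is a $j$-th step and, if so, the process that takes it, its natural law $P_j$, and a function $\xi_j$ of its outcome with
\begin{equation}\label{eq:tilt}
\E_{P_j}(\xi_j) = 0, \qquad |\xi_j| \le \delta/4.
\end{equation}
The \textit{target law} of the step is $Q_j(\omega) = P_j(\omega)\{1 + \xi_j(\omega)\}$, and we write $v_j = \E_{P_j}(\xi_j^2)$. In the terminology of \citet{levis2024}, a \textit{$Q$-policy} is any rule for generating outcomes, possibly with auxiliary randomness, under which the $j$-th outcome has law $Q_j$ given the transcript. All $Q$-policies produce the same distribution of transcripts. They differ in which processes must be corrupted.

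\begin{definition}[Stint policy]\label{def:stint}
Divide the steps of each process into consecutive \textit{stints}. A stint carries a number $L$, initially $1$, which is multiplied by $1 + \xi_j(\omega_j)$ after each of its steps, where $\omega_j$ is the outcome. The stint \textit{closes} as soon as $|L - 1| \ge \delta/2$. The first stint of every process opens at the start, and a later one opens just before its first step. On opening, a stint is \textit{marked} with probability $\delta$, independently of the past. In an unmarked stint, outcomes are drawn from their natural laws. In a marked stint, they are drawn from
\begin{equation}\label{eq:residual}
R_j(\omega) = P_j(\omega)\,\frac{L\{1 + \xi_j(\omega)\} - (1 - \delta)}{L - (1 - \delta)}.
\end{equation}
\end{definition}

As in the maximal policy of \citet{levis2024}, the target is split into a part shared with the natural law and a residual, and one intervenes only to supply the residual. Here the split is made once per stint. The marks are not part of the transcript, and only processes with a marked stint need to be corrupted.

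\begin{proposition}\label{prop:stint}
The stint policy is well defined and is a $Q$-policy. If $M$ denotes the number of stints that close, then:
\begin{enumerate}
\item[(a)] given the transcript, each opened stint is marked with probability at most $2\delta$;
\item[(b)] $\E(M) \le 8 \delta^{-2}\, \E\big(\sum_j v_j\big)$;
\item[(c)] the expected number of marked stints is at most $\delta\{n + \E(M)\}$.
\end{enumerate}
\end{proposition}

Parts (b) and (c) show that the cost is governed by the \textit{squares} of the tilts, whereas a step-by-step maximal coupling pays for their absolute values. Part (a) says that the transcript never reveals much about who is corrupted. We will use it to show that most messages come from correct processes.

\subsection{A quantitative valence}\label{sec:valence}
A reachable configuration is \textit{$v$-valent} if no configuration reachable from it contains the decision $1 - v$. Valence records whether the result is settled. We need to measure how far it is from being settled, in units of processes. Say that two configurations \textit{agree outside} $S$ if they have the same states at all processes outside $S$, and the same contents in all channels with both ends outside $S$. Write $\E^S$ for expectation over the configuration $C'$ produced from $C$ by one $S$-round with natural outcomes.

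\begin{proposition}\label{prop:valence}
Under Assumptions~\ref{ass:safety} and \ref{ass:term}, there is a real function $V(C, S)$, defined for reachable $C$ and $|S| \le t$, with the following properties.
\begin{enumerate}
\item[(a)] If $C$ and $\widetilde C$ agree outside $S$, then $V(C, S) = V(\widetilde C, S)$.
\item[(b)] If $|S| = t$, then $V(C, S) = 0$. If $|S| < t$, then $|V(C, S) - V(C, S \cup \{p\})| \le 1$ for all $p$.
\item[(c)] If $C$ is $1$-valent, then $V(C, S) = t - |S|$. If $C$ is $0$-valent, then $V(C, S) = -(t - |S|)$.
\item[(d)] If $|V(C, F)| < t - |F|$, then there are sets $S^+, S^- \supseteq F$, each of size less than $t$, with
\[\E^{S^+} V(C', F) \ \ge\ V(C, F) \ \ge\ \E^{S^-} V(C', F).\]
\end{enumerate}
\end{proposition}

The function $V$ is obtained from a sequence of two-obstacle problems, of the kind that arise in the stopping games of \citet{dynkin1969}. One can think of two players, who want the decisions $1$ and $0$ respectively, and each of whom may silence any process at unit cost. Because both have this option, no single process has much influence. Precisely, (a) and (b) give, for $|F| < t$,
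\begin{equation}\label{eq:lip}
|V(C, F) - V(\widetilde C, F)| \le 2 \quad \text{whenever $C$ and $\widetilde C$ agree outside $F \cup \{p\}$.}
\end{equation}
Part (d) says that the scheduler can push the mean of $V$ in either direction, without crashing anyone. Interpolating between the two pushes gives the following.

\begin{proposition}\label{prop:round}
Suppose $|V(C, F)| < t - |F|$, and let $s \in \{-1, 1\}$. Then no process has decided in $C$. Moreover, there is a round from $C$, with $S_p \supseteq F$ for all $p$, such that:
\begin{enumerate}
\item[(a)] at least one process outside $F$ takes a step;
\item[(b)] the mean $\mu$ of $V(C', F)$ under natural outcomes satisfies $0 \le s\{V(C, F) - \mu\} \le 2$;
\item[(c)] if the outcomes of the processes outside $F$ are revealed one at a time, then each changes the natural conditional mean of $V(C', F)$ by an amount $\Delta$ that, given the earlier outcomes, has natural mean zero and takes values in an interval of length $2$.
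\end{enumerate}
\end{proposition}

Under this schedule, with $F = \emptyset$ and $s$ the sign of $V$, the valence is a random walk with bounded steps and essentially no outward drift, and it must travel a distance of about $t$ before anyone decides. This already accounts for the crash bound of order $t^2$ steps. The improvement will come from tilting the steps.

\subsection{The target distribution}\label{sec:target}
A tilt of constant strength would let the walk escape occasionally, and avoiding this would cost logarithmic factors. We use a tilt that grows near the ends of the interval. For $T \ge 4$ and $|x| < T$, define
\[\psi(x) = \frac{1}{1 - x^2/T^2}, \qquad B = \frac{\delta T}{32}.\]

\begin{lemma}\label{lem:target}
Suppose $|x| < T$ and $\psi(x) \le B$. Let $\Delta$ have mean zero under $P$ and take values in an interval of length $2$. Define
\begin{equation}\label{eq:xi}
\xi = -\frac{4 x \psi(x)}{T^2}\, \Delta, \qquad Q = (1 + \xi) P, \qquad v = \E_P(\xi^2).
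\end{equation}
Then $\xi$ satisfies \eqref{eq:tilt}, $|x + \Delta| < T$ always, and
\[\E_Q\, \psi(x + \Delta) + \frac{v}{16} \ \le\ \psi(x) + \frac{12}{T^2}.\]
\end{lemma}

This one inequality controls both things that could go wrong. Summed over $N$ steps, it limits the chance that $\psi$ becomes large, and it bounds $\E(\sum_j v_j)$ by a multiple of $1 + N/T^2$.

\section{Lower Bounds}\label{sec:bounds}
We first describe the adversary, and then state what it achieves. It has an integer parameter $K$, the largest number of stints that any one process may use.

\subsection{The adversary}\label{sec:adversary}
Suppose that $1 \le K \le n/(2t)$ and $K t^3 \ge 10^{10} n^2$, and set
\begin{equation}\label{eq:params}
N = \left\lfloor 10^{-9}\, \frac{K t^5}{n^2} \right\rfloor, \qquad \delta = \frac{t}{20 n}, \qquad T = \frac t2.
\end{equation}
By Assumption~\ref{ass:safety} and Proposition~\ref{prop:valence}(c), $V(\cdot, \emptyset)$ equals $-t$ when all inputs are $0$, and $t$ when all inputs are $1$. By \eqref{eq:lip}, changing one input changes it by at most $2$. The adversary can therefore choose inputs whose initial configuration $C$ has $|V(C, \emptyset)| \le 1$.

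It maintains a set $F$ of \textit{retired} processes, a position $X$, and an offset $D$. Initially $F = \emptyset$, $X = V(C, \emptyset)$ and $D = 0$. Between rounds, $V(C, F) = X + D$. Each round has three parts.
\begin{enumerate}
\item Take the round given by Proposition~\ref{prop:round}, with $s = 1$ if $X \ge 0$ and $s = -1$ otherwise. Replace $X$ by $\mu - D$.
\item Let the processes outside $F$ take their steps one at a time. We call these the \textit{counted} steps. For each, define $\xi$ by \eqref{eq:xi}, with $x = X$ and with $\Delta$ as in Proposition~\ref{prop:round}(c). Generate the outcome by the stint policy, and add the realized $\Delta$ to $X$. Afterwards, let the processes in $F$ take their steps with natural outcomes, outside any stint.
\item Add to $F$ every process that has closed $K$ stints. Add to $D$ the resulting change in $V(C', F)$.
\end{enumerate}
The attack stops immediately after a counted step if
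\begin{equation}\label{eq:stop}
\psi(X) > B, \quad \text{or} \quad M \ge Kt/4, \quad \text{or} \quad N \text{ counted steps have been taken},
\end{equation}
where $M$ is the number of stints closed so far. From then on, all outcomes are natural and all messages are delivered fairly. In particular, retired processes are only delayed, and do not count as faults.

The adversary corrupts a process when one of its stints is first marked. If this would exceed $t$ corruptions, it abandons the attack in the same way. When $K = 1$, all marks are drawn at the start, and the adversary is static.

\subsection{Rounds and messages}

\begin{theorem}\label{thm:main}
Let a protocol satisfy Assumptions~\ref{ass:safety} and \ref{ass:term} with $t < n/3$. Let $K$ be an integer with $1 \le K \le n/(2t)$ and $K t^3 \ge 10^{10} n^2$, and define $N$ by \eqref{eq:params}. Against the adversary of Section~\ref{sec:adversary}, with probability at least $3/4$, both of the following happen before any process decides:
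\begin{enumerate}
\item[(a)] at least $N/n - 1$ rounds are completed;
\item[(b)] processes that are never corrupted send at least $N/4$ messages.
\end{enumerate}
\end{theorem}

The two extreme choices $K = 1$ and $K = \lfloor n/(2t) \rfloor \ge n/(4t)$ give the results announced in the introduction.

\begin{corollary}\label{cor:main}
There is an absolute constant $c_0$ such that the following holds for every asynchronous full-information protocol that solves Byzantine agreement with probability one against $t < n/3$ faults.
\begin{enumerate}
\item[(a)] If $t \ge c_0 n^{2/3}$, a static adversary forces $\Omega(t^5/n^3)$ rounds and $\Omega(t^5/n^2)$ messages from correct processes, in expectation.
\item[(b)] If $t \ge c_0 n^{1/2}$, an adaptive adversary forces $\Omega(t^4/n^2)$ rounds and $\Omega(t^4/n)$ messages from correct processes, in expectation.
\end{enumerate}
In particular, if $t = \Omega(n)$, then $\Omega(n^2)$ rounds and $\Omega(n^3)$ messages are necessary, even against a static adversary.
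\end{corollary}

Three comments may help in reading these bounds. First, the corrupted processes never equivocate, never crash, and never send a message that a correct process could not have sent. Devices that enforce consistent behavior, such as reliable broadcast, therefore cannot circumvent the theorem. Second, for $t$ much larger than $\sqrt n$, the adaptive bound improves the crash bound of order $t^2$ by a factor of order $t^2/n$. Below that threshold we claim no improvement.

Third, the message bound involves no convention about time, whereas the round bound refers to Definition~\ref{def:round}. Consider a protocol that is itself organized in rounds, in which a process sends its $r$-th message to everyone once it holds the $(r-1)$-th messages of $n - t$ processes. By induction, every process sends its $r$-th message in our $r$-th round. So Theorem~\ref{thm:main}(a) bounds the protocol's own round count, as well as the length of its longest causal chain of messages. If such a protocol also ignores late messages, then the withheld messages can be delivered at the end of each round without any effect. In that case the bound also holds for time measured in units of the longest message delay.

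\section{Discussion}\label{sec:discussion}
We have shown that, in an asynchronous network without secrets, Byzantine agreement is polynomially harder than agreement under crash faults. The argument separates two questions. Which distribution of coins would stall the protocol? And how few processes must be corrupted to produce that distribution? The valence function answers the first, with a tilt whose root mean square is of order $1/t$ per step. The choice of coupling answers the second, and supplies the whole factor of $t^2/n$ by which our bound exceeds the crash bound.

Several questions remain. First, we have not determined the exact complexity. Our bound is $n^2$ rounds, while the latency bound of \citet{king2016} is $n^{2.5}$, and we do not know whether $n^3$ messages suffice. Second, our scheduler may hold one message of a correct process for many rounds. For general protocols, we therefore make no claim about time normalized by the longest delay, or about the longest causal chain. Third, we assumed that protocols are correct with probability one. The protocols of \citet{kapron2010} show that a small error probability helps greatly against a static adversary, and it would be interesting to extend the adaptive bound to that setting. Finally, our bounds do not grow as $t/n$ approaches $1/3$, whereas the known upper bounds do \citep{huang2024}.

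\clearpage
\appendix

\section{Couplings}

\begin{proof}[Proof of Proposition~\ref{prop:stint}]
Before any step of a stint, $|L - 1| < \delta/2$. By \eqref{eq:tilt}, the updated value satisfies
\begin{equation}\label{eq:Lrange}
1 - \delta \ <\ L(1 + \xi_j) \ \le\ (1 + \delta/2)(1 + \delta/4) \ \le\ 1 + \delta.
\end{equation}
Hence $R_j$ is nonnegative, and it sums to one because $\E_{P_j}(\xi_j) = 0$.

We claim that, given the transcript, the marks of the opened stints are independent, and that a stint with current value $L$ is unmarked with probability $(1 - \delta)/L$. This is true of a newly opened stint. Suppose it holds before step $j$. Given the transcript, the law of the outcome depends on the marks only through the mark of the stint containing the step, and
\begin{align*}
\Pr(\text{unmarked},\, \omega) &= \frac{1 - \delta}{L}\, P_j(\omega), \\
\Pr(\text{marked},\, \omega) &= \frac{L - (1 - \delta)}{L}\, R_j(\omega) = \frac{L\{1 + \xi_j(\omega)\} - (1 - \delta)}{L}\, P_j(\omega).
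\end{align*}
The sum is $Q_j(\omega)$, so the policy is a $Q$-policy. By Bayes' rule, the stint is now unmarked with probability $(1 - \delta)/[L\{1 + \xi_j(\omega)\}]$. The other marks keep their laws and remain independent. This proves the claim. Part (a) follows from \eqref{eq:Lrange}, since $1 - (1 - \delta)/(1 + \delta) \le 2\delta$.

For (b), let $U$ be the sum of $(L - 1)^2$ over all opened stints. Step $j$ increases $U$ by $2(L - 1)L\xi_j + L^2 \xi_j^2$. We have $\E_{Q_j}(\xi_j) = v_j$ and $\E_{Q_j}(\xi_j^2) \le (1 + \delta/4) v_j$. The conditional mean of the increase is therefore at most
\[\left\{\delta(1 + \delta/2) + (1 + \delta/2)^2 (1 + \delta/4)\right\} v_j \le 2 v_j.\]
Each closed stint contributes at least $\delta^2/4$ to the final value of $U$. Thus $\delta^2 \E(M)/4 \le 2\E(\sum_j v_j)$.

For (c), at most $n + M$ stints are opened, and each is marked with probability $\delta$ given everything that precedes its opening.
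\end{proof}

\section{Valence}

\begin{proof}[Proof of Proposition~\ref{prop:valence}]
Call $C$ \textit{$S$-terminal} if all processes outside $S$ have decided. By Assumption~\ref{ass:safety}, their decisions are then equal. We define $V(\cdot, S)$ by downward induction on $|S|$. Along with (a)--(c), we maintain that at an $S$-terminal configuration $V(C, S)$ equals $t - |S|$ if the decision is $1$, and $-(t - |S|)$ if it is $0$. For $|S| = t$ we put $V = 0$, and all these statements hold.

Now let $m = t - |S| \ge 1$, and define the obstacles
\[\ell(C) = \max_{p \notin S} V(C, S \cup \{p\}) - 1, \qquad u(C) = \min_{p \notin S} V(C, S \cup \{p\}) + 1.\]
We have $\ell \le u$. This is clear if $m = 1$. If $m \ge 2$, then $V(C, S \cup \{p\})$ and $V(C, S \cup \{q\})$ are both within $1$ of $V(C, S \cup \{p, q\})$. Also $|V(C, S \cup \{p\})| \le m - 1$ by (b), so that $-m \le \ell \le u \le m$.

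We seek a function $W$ that equals $\pm m$, according to the decision, at $S$-terminal configurations, and elsewhere satisfies
\begin{equation}\label{eq:obstacle}
W(C) = \max\left[\ell(C),\, \min\left\{u(C),\, \E^S W(C')\right\}\right].
\end{equation}
Let $W_0$ take the prescribed values at $S$-terminal configurations, and equal $\ell$ elsewhere. Obtain $W_{k+1}$ by keeping the terminal values and applying the right side of \eqref{eq:obstacle} to $W_k$. Then $W_1 \ge W_0$ and the update is monotone, so the $W_k$ increase to a limit $W$ with $|W| \le m$. By bounded convergence, $W$ satisfies \eqref{eq:obstacle}. Set $V(\cdot, S) = W$.

\smallskip
\noindent\textit{Part (a).} The obstacles, the terminal condition, and the law of the part of $C'$ outside $S$ after an $S$-round all depend only on the part of $C$ outside $S$. The same is therefore true of each $W_k$, and of $W$.

\smallskip
\noindent\textit{Part (b).} We need $\ell \le W \le u$. At a nonterminal configuration this follows from \eqref{eq:obstacle}. An $S$-terminal configuration is also $(S \cup \{p\})$-terminal, with the same decision. There, $V(C, S) = \pm m$ and $V(C, S \cup \{p\}) = \pm(m - 1)$, with the same sign.

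\smallskip
\noindent\textit{Part (c).} The set of $1$-valent configurations is closed under steps, and $u = m$ on it by induction. As $W \le m$, equation \eqref{eq:obstacle} gives $W(C) \ge \E^S W(C')$ at its nonterminal members. So along repeated $S$-rounds from a $1$-valent $C$, stopped at the first $S$-terminal configuration, $W$ is a bounded supermartingale. By Assumption~\ref{ass:term} such a configuration is reached almost surely, and there $W = m$. Hence $W(C) = m$. The $0$-valent case is symmetric, with $\ell = -m$.

\smallskip
\noindent\textit{Part (d).} By (c), $C$ is neither $0$-valent nor $1$-valent. By Assumption~\ref{ass:safety}, it therefore contains no decision. Choose an inclusion-maximal set $S \supseteq F$ with $|S| \le t$ and
\[V(C, S) - |S \setminus F| = V(C, F).\]
Such a set exists, because $F$ satisfies the equation. If $|S| = t$, then $V(C, F) = -(t - |F|)$, contrary to hypothesis. So $|S| < t$. By (b) and maximality, $V(C, S \cup \{p\}) - 1 < V(C, S)$ for every $p \notin S$. In other words, $V(C, S)$ lies strictly above the lower obstacle. Since $C$ is not $S$-terminal, \eqref{eq:obstacle} yields $\E^S V(C', S) \ge V(C, S)$. Using (b) again,
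\[\E^S V(C', F) \ \ge\ \E^S V(C', S) - |S \setminus F| \ \ge\ V(C, S) - |S \setminus F| \ =\ V(C, F).\]
We take $S^+ = S$. For $S^-$, choose a maximal $S \supseteq F$ with $|S| \le t$ and $V(C, S) + |S \setminus F| = V(C, F)$. Then $|S| < t$ and $V(C, S)$ lies strictly below the upper obstacle. Hence $\E^S V(C', S) \le V(C, S)$, and the same calculation applies with the signs reversed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
We have just seen that $C$ contains no decision. Take $S^+$ and $S^-$ from Proposition~\ref{prop:valence}(d). Some process $p^+ \notin S^+$ takes a step in the $S^+$-round from $C$. Otherwise no process outside $S^+$ would ever step under repeated $S^+$-rounds, contradicting Assumption~\ref{ass:term}. Likewise, some $p^- \notin S^-$ takes a step in the $S^-$-round. Neither process is in $F$.

Order the processes with $p^-$ first. For $0 \le i \le n$, consider the round in which the first $i$ processes use $S_p = S^-$ and the rest use $S_p = S^+$. Each of these rounds satisfies (a), because $p^+$ steps when $i = 0$ and $p^-$ steps when $i \ge 1$.

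Let $\mu_i$ be the mean of $V(C', F)$ in the $i$-th of these rounds, so that $\mu_0 \ge V(C, F) \ge \mu_n$. Consecutive rounds differ only in the batch of one process $p$. If all other processes are given the same outcomes in both, then the resulting configurations agree outside $\{p\}$. By \eqref{eq:lip}, $|\mu_i - \mu_{i-1}| \le 2$. For $s = 1$, choose the first $i$ with $\mu_i \le V(C, F)$. For $s = -1$, choose the last $i$ with $\mu_i \ge V(C, F)$. This gives (b).

Finally, $V(C', F)$ is a function of the outcomes of the processes outside $F$, by Proposition~\ref{prop:valence}(a). Under the natural laws these outcomes are independent, and by \eqref{eq:lip}, changing one of them changes $V(C', F)$ by at most $2$. Averaging over the outcomes not yet revealed preserves this bound, which proves (c).
\end{proof}

\section{Lower bound results}

\begin{proof}[Proof of Lemma~\ref{lem:target}]
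Write $\psi = \psi(x)$ and $\sigma^2 = \E_P(\Delta^2)$. The hypotheses on $\Delta$ imply $|\Delta| \le 2$ and $\sigma^2 \le 1$. Thus $\E_P(\xi) = 0$ and $|\xi| \le 8B/T = \delta/4$. If $|x' - x| \le 2$, then
\[1 - \frac{x'^2}{T^2} \ \ge\ \frac1\psi - \frac{4T + 4}{T^2} \ \ge\ \frac1\psi - \frac5T \ \ge\ \frac1\psi\left(1 - \frac{5\delta}{32}\right),\]
where we used $T \ge 4$ and $\psi \le B$. Hence $|x'| < T$ and $\psi(x') \le 1.01\, \psi$.

Using the identity $x^2 \psi / T^2 = \psi - 1$, we find
\[\psi' = \frac{2x\psi^2}{T^2}, \qquad \psi'' = \frac{8\psi^3 - 6\psi^2}{T^2} \le \frac{8\psi^3}{T^2}.\]
Moreover, $\E_Q(\Delta) = \E_P(\xi\Delta) = -4x\psi\sigma^2/T^2$ and $\E_Q(\Delta^2) \le (1 + \delta/4)\sigma^2$. Since $4 (1.01)^3 (1 + \delta/4) \le 5$, Taylor's theorem gives
\[\E_Q\, \psi(x + \Delta) - \psi \ \le\ \left\{-8(\psi^3 - \psi^2) + 5\psi^3\right\} \frac{\sigma^2}{T^2} \ \le\ (12 - \psi^2)\, \frac{\sigma^2}{T^2}.\]
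The last inequality holds because $9z^2 - 3z^3 \le 12$ for all $z \ge 0$. The result follows from $\sigma^2 \le 1$ and $v \le 16\psi^2\sigma^2/T^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The conditions on $K$ give $t^2 \ge 10^{10} n^2/(Kt) \ge 2 \cdot 10^{10} n$. Consequently,
\[N \ge t^2 \ge 2n, \qquad T \ge 4, \qquad B = \frac{t^2}{1280\, n} \ge 2, \qquad \delta \le \frac1{60}, \qquad K\delta \le \frac1{40}.\]
We analyze the attack without its cap on corruptions. The capped attack coincides with it whenever at most $t$ stints are marked. Steps of retired processes do not depend on the marks, so they may be included in the transcript without affecting Proposition~\ref{prop:stint}.

\smallskip
\noindent\textit{The attack is well defined.} We claim that at the start of every round,
\[V(C, F) = X + D, \qquad |D| \le |F| < t/4, \qquad |X| < T, \qquad \psi(X) \le B.\]
This holds initially. It implies $|V(C, F)| < 3t/4 < t - |F|$, so Proposition~\ref{prop:round} applies and no process has decided.

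Part 1 of the round replaces $X$ by a number of absolute value at most $\max\{|X|, 2\}$. Since $\psi(2) \le 2$, the bound $\psi(X) \le B$ is preserved, and $\psi(X)$ increases by at most $\psi(2) - 1 \le 8/T^2$. In part 2, Lemma~\ref{lem:target} applies at every counted step until the attack stops. If the round is completed, then $X + D = V(C', F)$ and $M < Kt/4$. After part 3, we thus have $|F| \le M/K < t/4$. By Proposition~\ref{prop:valence}(b), $D$ changes by at most the number of newly retired processes. This proves the claim.

Each process takes at most one step per round, so it opens at most $K$ stints. Every round that is begun contains a counted step, so at most $N$ rounds are begun.

\smallskip
\noindent\textit{The attack rarely stops early.} By Proposition~\ref{prop:stint}, each counted outcome has its target law given the transcript. We sum Lemma~\ref{lem:target} over the at most $N$ counted steps, and add the increases from part 1. Since $\psi(X) \le 2$ initially, the final position satisfies
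\[\E\, \psi(X) + \frac1{16}\, \E\Big(\sum_j v_j\Big) \ \le\ 2 + \frac{20 N}{T^2} \ \le\ \frac{82 N}{t^2}.\]
By Markov's inequality and $Kt/n \le 1/2$,
\[\Pr\{\psi(X) > B\} \ \le\ 82 \cdot 1280\, \frac{Nn}{t^4} \ \le\ 82 \cdot 1280 \cdot 10^{-9}\, \frac{Kt}{n} \ \le\ 10^{-4}.\]
By Proposition~\ref{prop:stint}(b),
\[\E(M) \ \le\ 8 \cdot \frac{400 n^2}{t^2} \cdot 16 \cdot \frac{82 N}{t^2} \ \le\ \frac{Kt}{200},\]
so $\Pr(M \ge Kt/4) \le 0.02$. Outside these two events, the attack takes $N$ counted steps.

\smallskip
\noindent\textit{Few processes are corrupted.} By Proposition~\ref{prop:stint}(c), the expected number of marked stints is at most $\delta n + \delta K t/200 \le t/20 + t/8000$. More than $t$ stints are therefore marked with probability at most $0.051$.

\smallskip
\noindent\textit{Counting rounds and messages.} Suppose that $N$ counted steps are taken, the last of them in round $r$. A round has at most $n$ steps, so $r \ge N/n$. No process has decided at the start of round $r$, which gives (a).

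Every step other than the first step of a process consumes a message. Hence at least $N - n \ge N/2$ distinct messages are consumed in counted steps, and all of them were sent before round $r$ began. This set of messages is determined by the transcript. Given the transcript, the sender of any one of them has a marked stint with probability at most $2K\delta \le 1/20$, by Proposition~\ref{prop:stint}(a). By Markov's inequality, the probability that more than half of these messages have such a sender is at most $0.1$. Otherwise, at least $N/4$ of them were sent by processes that are never corrupted, which gives (b).

The exceptional events have total probability at most $10^{-4} + 0.02 + 0.051 + 0.1 < 1/4$.
\end{proof}

\end{document}
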